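\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremintro}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\J{\mathcal{J}}
\def\SS{\mathcal{S}}
\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\g{\gamma}
\def\G{\Gamma}
\def\ve{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{The Plateau problem for complete minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53A10; Secondary 53C42, 49Q05, 54E52}
\keywords{Complete minimal surfaces, Plateau problem, Calabi--Yau problem, Baire category}

\begin{abstract}
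We prove that a generic Jordan curve in $\R^3$, in the sense of Baire category for the uniform topology, bounds uncountably many complete immersed minimal surfaces of each genus. More generally, for a generic finite family of Jordan curves in $\R^n$, $n\ge3$, the complete surfaces form a dense $G_\delta$ set among the immersed solutions of the Plateau problem of any given finite orientable type.

The main tool is a stability theorem: a nondegenerate compact minimal surface, of any index, persists under all uniformly small perturbations of its boundary.
\end{abstract}

\maketitle

\section{Introduction}

Nadirashvili's complete bounded minimal disk \cite{N} disproved a conjecture of Calabi in 1996. Eleven years later, Mart\'in and Nadirashvili \cite{MN} connected this example with the problem of Plateau, solved for disks by Douglas \cite{D} and Rad\'o \cite{R}. They found Jordan curves in $\R^3$ which bound complete minimal disks, and showed that such curves are dense. Alarc\'on \cite{A}, building on \cite{AFM}, obtained complete minimal surfaces of any finite topology which extend continuously and injectively to the boundary, with a boundary of Hausdorff dimension one. Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c and L\'opez \cite{ADFL} then proved that every bordered Riemann surface is a complete minimal surface in $\R^n$ bounded by Jordan curves. See \cite{AF1,AF2,AFL} for later developments.

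In all these theorems the boundary is an output of the construction. In the Plateau problem it is the datum, and the natural question is which curves can be prescribed. We use the following terminology.

\begin{definition}
Let $S$ be a compact connected oriented surface with nonempty boundary. A \emph{contour} is an injective continuous map $c:\partial S\to\R^n$. A \emph{solution} for $c$ is a continuous map $X:S\to\R^n$ with $X|_{\partial S}=c$ whose restriction to the interior $S^\circ$ is a minimal immersion. It is \emph{complete} if the induced metric on $S^\circ$ is complete.
\end{definition}

Contours form a Baire space in the uniform topology. A property is \emph{generic} if it holds on a countable intersection of dense open sets. Density leaves open the possibility that the contours with a complete solution are exceptional. We show that the opposite is true.

\begin{theoremintro}
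A generic Jordan curve in $\R^3$ bounds uncountably many complete immersed minimal surfaces of each genus $g\geq0$. A generic Jordan curve in $\R^n$, $n\geq 4$, bounds complete immersed minimal surfaces of each genus, and embedded ones if $n\geq5$.
\end{theoremintro}

In fact completeness is the typical behavior of a solution.

\begin{theoremintro}
For a generic contour in $\R^n$, $n\geq3$, with any number of components, the complete solutions form a dense $G_\delta$ subset of the space of all solutions of each topological type. In particular, every solution is a uniform limit of complete solutions with the same boundary.
\end{theoremintro}

By contrast, a generic smooth Jordan curve bounds only finitely many minimal disks \cite{BT}. Curves which bound uncountably many go back to L\'evy and Courant \cite{Co}. Since a generic contour has Hausdorff dimension one, the above theorems contain the existence and density statements of \cite{MN,A} for immersed solutions.

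Completeness is known to be generic in spaces of minimal \emph{immersions}; see \cite{AL}. Results of that kind do not pass to boundary values by any formal argument, because the image of a residual set may be meager. What is missing is a way to keep a minimal surface when its boundary is moved. The surfaces in question are highly unstable, so they cannot be recovered by minimizing area. The implicit function theorem \cite{BT,W1} allows only perturbations which are small in a smooth norm. We prove that uniform smallness is enough.

\begin{theoremintro}
Let $X:S\to\R^n$ be a compact domain of an immersed minimal surface, with smooth embedded boundary and with no nonzero Jacobi field vanishing on $\partial S$. Then every contour uniformly close to $X|_{\partial S}$ bounds a possibly branched minimal surface of the same topological type, which is close to $X$ uniformly on $S$ and smoothly on compact subsets of $S^\circ$.
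\end{theoremintro}

The new contour may have infinite length and be knotted in any way. In $\R^3$ branch points are a real difficulty, since those of odd order cannot be removed by perturbation. The surface we construct minimizes area near its boundary, and this excludes branch points for generic contours.

The proof cuts $S$ into a thin collar and an inner part which carries the whole index. We span the collar by least area annuli and the inner part by a nearby unstable minimal graph, and we \emph{minimize} the total area over the interface. This is a form of the saddle point reduction of \cite{CL}, and it is close in spirit to White's minimax theorem \cite{W2}. Completeness comes from \cite{ADFL}, and the two ingredients are joined by a theorem of Kuratowski--Ulam type \cite{MT}.

We do not characterize the contours which have a complete solution. They must be very irregular: Proposition \ref{pro: holder} rules out all H\"older curves, including snowflakes and Brownian loops. Also, by Colding and Minicozzi \cite{CM}, our complete surfaces in $\R^3$ are never embedded.

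\section{Preliminaries}

Here we fix the notation and collect the results used later. Throughout, $n\geq3$.

\subsection{Spaces of curves and surfaces}

Let $S=S_{g,m}$ be the smooth compact connected oriented surface of genus $g$ with $m\geq1$ boundary circles. We identify $\partial S$ with a fixed union of $m$ circles, and call $\J$ the space of contours. Let $\F$ be the Fr\'echet space of continuous maps $S\to\R^n$ which are smooth in $S^\circ$. Convergence in $\F$ is uniform on $S$ and smooth on compact subsets of $S^\circ$. We denote by $\SS=\SS(S)\subset\F$ the set of all solutions for all contours, and put
\[
\pi:\SS\to\J,\quad \pi(X)=X|_{\partial S},\qquad \SS_c=\pi^{-1}(c).
\]
Both $\J$ and $\SS$ are $G_\delta$ subsets of separable Fr\'echet spaces, so they are Polish spaces, and so is $\SS_c$.

A \emph{branched solution} is a map in $\F$ whose boundary values form a contour and which is conformal and harmonic for some complex structure on $S^\circ$. Two solutions are \emph{equivalent} if they differ by a diffeomorphism of $S^\circ$.

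\begin{definition}
A solution is \emph{regular} if it extends as a minimal immersion to an open surface containing $S$, and has no nonzero Jacobi normal field vanishing on $\partial S$. A contour in $\R^3$ is \emph{rough} if none of its subarcs lies in a $C^1$ surface.
\end{definition}

Rough contours are generic. Indeed, if $c$ is not rough, there are a rational interval $I$ and a unit vector $e$ such that $|\langle c(s)-c(t),e\rangle|\le\frac12|c(s)-c(t)|$ for all $s,t\in I$. For fixed $I$, the existence of such an $e$ is a closed condition on $c$. It is destroyed by inserting in $c(I)$ three short segments close to the coordinate directions.

By mollifying in the angular variable, any orientation preserving homeomorphism of $\partial S$ which preserves each circle extends to a homeomorphism of $S$ which is a diffeomorphism of $S^\circ$ and is supported in a prescribed collar. If the given homeomorphism is close to the identity, so is the extension. We use this to adjust boundary parametrizations.

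\subsection{Minimal surfaces background}

We need the following results.
\begin{enumerate}[\rm (F1)]
\item \cite[Theorem 1.1 and \S4]{ADFL} Let $Y$ be a conformal minimal immersion of class $C^1$ of a compact bordered Riemann surface $M$ into $\R^n$. Then $Y$ is a uniform limit of continuous maps which are injective on $\partial M$ and are complete conformal minimal immersions in the interior. If $n\ge5$, they can be taken injective on $M$. Moreover, $Y$ is a $C^1$ limit of conformal minimal immersions which embed $\partial M$.

\item \cite[Theorem 3.6.1]{AFL} Let $K$ be the union of a smooth compact domain $M$ in an open Riemann surface and finitely many disjoint smooth arcs, attached transversally to $M$ at their endpoints. Let $Y:K\to\R^n$ be the restriction of a conformal minimal immersion near $M$, and a smooth immersion on each arc. Then $Y$ is a uniform limit of conformal minimal immersions defined near $K$. (The null $1$-form required in \cite{AFL} is obtained by extending the conormal field of $Y$ to a unit normal field along each arc.)

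\item \cite{Mo,J} Let $N$ be a complete manifold which is homogeneously regular. Two disjoint rectifiable Jordan curves in $N$ which are freely homotopic and not contractible bound an annulus of least area. It is given by a continuous map of a compact flat cylinder which is conformal and harmonic inside and monotone on the boundary.

\item \cite[Chapter 2]{DHT} Let $u_j$ be uniformly convergent conformal harmonic maps of a closed half-disk into $\R^n$, with bounded areas. Assume that they map the diameter monotonically into curves which are bounded in $C^{2,\alpha}$ and converge in $C^1$ to an embedded regular curve. Then $u_j$ converges in $C^2$ on smaller half-disks.

\item \cite{O,G} Call a branch point of a minimal surface in $\R^3$ \emph{false} if the map is locally a branched covering of an embedded disk, and \emph{true} otherwise. Near a true branch point, the area can be decreased by modifying the map on an arbitrarily small disk, keeping the new values close to the old ones. A least area disk spanning a smooth Jordan curve in $\R^3$ has no interior branch points.

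\item \cite{Sc} On a stable orientable minimal surface in $\R^3$, the norm of the second fundamental form is at most a universal constant divided by the intrinsic distance to the boundary.
\end{enumerate}

\subsection{Baire category}

The following is a version of the Kuratowski--Ulam theorem; compare \cite[Appendix A]{MT}.

\begin{lemma}\label{lem: baire}
Let $\pi:Z\to Y$ be a continuous map of Polish spaces such that the image of each nonempty open set is dense in some nonempty open set. Let $G\subset Z$ be a dense $G_\delta$ set. Then $\overline{\pi(U)}\setminus\pi(U\cap G)$ is meager for every open $U\subset Z$. Consequently $G\cap\pi^{-1}(y)$ is dense in $\pi^{-1}(y)$ for generic $y\in Y$.
\end{lemma}

\begin{proof}
By hypothesis, preimages of closed nowhere dense sets are nowhere dense. So the image of a nonmeager set is nonmeager. The set $P=\pi(U\cap G)$ is analytic, and therefore has the Baire property \cite{Ke}. If $\overline{\pi(U)}\setminus P$ were nonmeager, it would be comeager in a nonempty open set $W\subset\overline{\pi(U)}$. But $U\cap G\cap\pi^{-1}(W)$ is nonmeager, hence so is $P\cap W$, a contradiction. For the last assertion, let $U$ run through a countable basis.
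\end{proof}

\subsection{Preliminary lemmas}

The first lemma is essentially due to Douglas \cite{D}.

\begin{lemma}\label{lem: douglas}
Let $u(\theta,t)$ be a bounded nonconstant conformal harmonic map on $(\R/2\pi\Z)\times(0,t_0)$. Suppose that its boundary values at $t=0$ are almost everywhere $\g\circ h$, where $\g$ is a Jordan curve and $h$ is nondecreasing, with $h(\theta+2\pi)=h(\theta)+2\pi$. Then $h$ is a homeomorphism, and $u$ extends continuously to $t=0$.
\end{lemma}

\begin{proof}
If $h$ were constant on an interval, $u$ would extend across it by reflection, with $u_\theta=0$ there. Conformality would give $u_t=0$ as well, and $u$ would be constant. So $h$ is strictly increasing, and its jumps are smaller than $2\pi$. At a jump, $\g\circ h$ would have different one-sided limits. The dilations of $u$ about that point would converge to a nonconstant affine function of the polar angle, which has rank one and is not conformal. Hence $\g\circ h$ is continuous, and the Poisson formula finishes the proof.
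\end{proof}

It follows that our solutions are solutions in the classical sense.

\begin{lemma}\label{lem: conformal}
For $X\in\SS$ there are a compact bordered Riemann surface $M$ and a homeomorphism $F:M\to S$, smooth in the interior, such that $X\circ F$ is conformal.
\end{lemma}

\begin{proof}
Give $S^\circ$ the induced conformal structure. No end is a puncture, since the bounded harmonic map $X$ would have a limit there. So each end has a conformal parametrization $F(\theta,t)$ by a cylinder as in Lemma \ref{lem: douglas}. For almost every $\theta$, the map $X\circ F$ has a limit as $t\to0$. Since $X|_{\partial S}$ is injective, the curve $F(\theta,\cdot)$ then converges to a point of $\partial S$. These curves are disjoint, so their endpoints depend monotonically on $\theta$. By Lemma \ref{lem: douglas}, $X\circ F$ extends continuously, and is a homeomorphism from the boundary circle onto the corresponding curve. Using the injectivity of $X|_{\partial S}$ again, $F$ extends to a homeomorphism.
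\end{proof}

\begin{lemma}\label{lem: approx}
The following assertions hold.
\begin{enumerate}[\rm (a)]
\item The complete solutions form a dense $G_\delta$ set in $\SS$. If $n\geq5$, so do the complete injective solutions.
\item The nonflat regular solutions are dense in $\SS$.
\item If $n\geq4$, every nonflat branched solution lies in the closure of $\SS$ in $\F$.
\item $\pi(\SS(S_{0,1}))$ is dense in $\J$, and $\pi(\SS(S_{g,m}))\subset\overline{\pi(\SS(S_{g+1,m}))}$.
\end{enumerate}
\end{lemma}

\begin{proof}
To \emph{shrink} $Y\in\F$ is to compose it with a smooth embedding $S\to S^\circ$ which is uniformly close to the identity, and equal to it on a large compact set. The result is close to $Y$ in $\F$. Shrinking a solution gives a conformal minimal immersion of a compact bordered Riemann surface, smooth up to the boundary.

(a) Density follows by shrinking and (F1). Fix $p_0\in S^\circ$. For each $k$, it is an open condition that the distance from $p_0$ to the complement of some compact subset of $S^\circ$ exceeds $k$. Completeness is the conjunction of these conditions. Injectivity on $S$ is also a $G_\delta$ condition.

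(b) Complete solutions are nonflat. Shrink one, make its boundary embedded by (F1), and shrink it slightly further along a one-parameter family of strictly decreasing domains. The boundary remains embedded. The Dirichlet eigenvalues of the Jacobi operator increase strictly \cite{Sm}, so all but finitely many of these domains give regular solutions.

(c) After shrinking, we have a nonflat conformal harmonic map $Y$ near a compact bordered Riemann surface $M$. Write $2\partial Y=f\theta$, where $\theta$ is a holomorphic $1$-form without zeros. Then $f\cdot f=0$ for the complex bilinear product. Write $f=hf_1$, where $h$ is a holomorphic function and $f_1$ has no zeros. As $n\geq4$, there are independent $a,b\in\C^n$ with $a\cdot a=a\cdot b=b\cdot b=0$. After a generic complex rotation of this pair, $f_1\cdot a\neq0$ at the zeros of $h$. Put
\[
e=(f_1\cdot b)\,a-(f_1\cdot a)\,b .
\]
Then $e\cdot e=e\cdot f_1=0$, and $e,f_1$ are independent at the zeros of $h$. So $f+\ve e$ is null and has no zeros on $M$, for small $\ve\ne0$.

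We correct the periods as in \cite[Lemma 3.2.1]{AFL}. Let $\mathfrak g=\mathfrak{so}(n,\C)\oplus\C\,\mathrm{Id}$. If $\zeta\neq0$ is null, $\mathfrak g\zeta$ is the hyperplane $\zeta^\perp$. Since $Y$ is nonflat, $f$ takes two nonproportional values on each loop of a homology basis, and the two hyperplanes span $\C^n$. By Mergelyan's theorem there are holomorphic maps $a_i:M\to\mathfrak g$ such that the periods of $\exp(\sum t_ia_i)f\theta$ define a submersion at $t=0$. For small $\ve$ there is then a small $t$ for which $\exp(\sum t_ia_i)(f+\ve e)\theta$ has the periods of $f\theta$. Its real integral is a conformal minimal immersion close to $Y$. Now apply (F1).

(d) Smooth nonplanar Jordan curves are dense, and each bounds a least area disk. This disk is a solution if $n=3$, by (F5), and a limit of solutions if $n\geq 4$, by (c). For the second assertion we may start from a regular solution $X$, by (b). In a larger Riemann surface, attach to $S$ two disjoint arcs whose endpoints are interlaced in a short boundary arc $I$. Extend $X$ to these arcs with values in a small ball containing $X(I)$, and apply (F2). A thin regular neighborhood of the resulting set is of type $S_{g+1,m}$. The image of its boundary follows $X|_{\partial S\setminus I}$ and otherwise stays in that ball, so it has a parametrization uniformly close to $\pi(X)$. Finally, apply (F1).
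\end{proof}

\section{Main lemma}

This section proves the stability theorem of the introduction, with the additional information needed in $\R^3$.

\begin{lemma}\label{lem: main}
Let $X\in\SS$ be regular, and let $c_j\in\J$ converge to $c=\pi(X)$. For all large $j$ there is a branched solution $X_j$ such that:
\begin{enumerate}[\rm ({L\ref{lem: main}}.1)]
\item $X_j|_{\partial S}=c_j$.
\item $X_j\to X$ in $\F$.
\item If $n=3$ and $c_j$ is rough, then $X_j$ has no branch points and is not complete.
\end{enumerate}
\end{lemma}

We fix $X$ for the rest of the section.

\subsection{A convexity property of the area}

For a Lipschitz normal field $w$ along a compact domain $D\subset S$, let $A_D(w)$ be the area of the graph $X+w$. Put $\|w\|_*=\|w\|_{\infty}+\|\nabla w\|_{\infty}$, and write $\|w\|$ for the $H^1$ norm. We call $w$ \emph{minimal} if its graph is minimal. Let $Q=A_S''(0)$ be the index form on the space $H$ of normal fields of class $H^1_0(S)$. The area integrand is smooth, so for small $\|w\|_*$,
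\begin{equation}\label{ecu: taylor}
|A_D''(w)[v,v']-A_D''(0)[v,v']|\leq \mathrm{const}\,\|w\|_*\|v\|\,\|v'\|,
\end{equation}
with a constant independent of $D$.

Choose a space $V$ of smooth normal fields with compact support in $S^\circ$, on which $Q$ is negative definite, and whose dimension is the index of $Q$. Write $\supp V$ for the union of their supports. Then $H=V\oplus V^\perp$, where $V^\perp$ is the $Q$-orthogonal complement, and $Q\geq0$ on $V^\perp$. A vector $v\in V^\perp$ with $Q(v,v)=0$ would lie in the kernel of $Q$, which is trivial. Since $Q$ is a compact perturbation of the $H^1$ product, there is $\kappa>0$ with
\begin{equation}\label{ecu: coercive}
Q(v,v)\geq 3\kappa\|v\|^2\quad\text{for all }v\in V^\perp .
\end{equation}

\begin{lemma}\label{lem: convex}
There is $\ve_0>0$ with the following property. Let $D\subset S$ be a smooth compact domain which either contains $\supp V$ in its interior or is disjoint from it. Let $w_0,w_1$ be normal fields on $D$ with $\|w_i\|_*\leq\ve_0$, equal on $\partial D$, and both minimal near $D\cap\supp V$. If $v=w_1-w_0$, then
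\[
\frac{d^2}{ds^2}A_D(w_0+sv)\geq\kappa\|v\|^2,\qquad 0\leq s\leq1.
\]
In particular, if $w_0$ is minimal on $D$, then
\begin{equation}\label{ecu: convex}
A_D(w_1)\geq A_D(w_0)+\tfrac{\kappa}2\|v\|^2,\qquad A_D'(w_1)[v]\geq\kappa\|v\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Extend $v$ by zero, and write $v=\varphi+v^\perp$ with $\varphi\in V$ and $v^\perp\in V^\perp$. If $D$ is disjoint from $\supp V$, then $\varphi=0$. Otherwise
\[
0=A_D'(w_1)[\varphi]-A_D'(w_0)[\varphi]=\int_0^1A_D''(w_0+sv)[v,\varphi]\,ds .
\]
By \eqref{ecu: taylor}, $|Q(\varphi,\varphi)|=|Q(v,\varphi)|\leq\mathrm{const}\,\ve_0\|v\|\,\|\varphi\|$. As $Q$ is definite on $V$, this gives $\|\varphi\|\leq\mathrm{const}\,\ve_0\|v\|$. For small $\ve_0$, inequality \eqref{ecu: coercive} yields $Q(v,v)\geq2\kappa\|v\|^2$. One more use of \eqref{ecu: taylor} concludes the proof.
\end{proof}

Fix $\alpha\in(0,1)$, and let $D$ be as in the lemma. A Jacobi field on $D$ vanishing on $\partial D$, extended by zero, lies in $V^\perp$ and has $Q(v,v)=0$. Hence it is zero. By the implicit function theorem, all small $C^{2,\alpha}$ data on $\partial D$ are the boundary values of a minimal field on $D$, whose $C^{2,\alpha}$ norm is at most a constant times that of the data. By \eqref{ecu: convex}, it is the only such minimal field with $\|\cdot\|_*\leq\ve_0$.

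\subsection{Minimal annuli in a thin tube}

We work near one curve $\G$ of $c$. The same construction is carried out near each of the others. Let $\Sigma$ be an embedded open annular neighborhood of $\G$ in the extension of $X$. Let $T$ be the open tubular neighborhood of $\G$ in $\R^n$ of small radius $r$.

In the coordinates $(s,y)$ given by arclength and a parallel normal frame, the Euclidean metric is $(1-\langle\vec k,y\rangle)^2ds^2+dy^2$, where $\vec k$ is the curvature vector of $\G$. Let $\widehat T$ be the whole normal bundle of $\G$ with the metric
\[
\big(1-\zeta(|y|/r)\langle\vec k,y\rangle\big)^2ds^2+dy^2,
\]
where $\zeta$ is a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. It contains $T$ isometrically and is homogeneously regular. The Hessian of $\rho=|y|^2$ has $n-1$ eigenvalues equal to $2$, and one of size $O(r)$. So, for small $r$,
\begin{equation}\label{ecu: rho}
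\Delta\rho\geq1\quad\text{on every minimal surface in }\widehat T .
\end{equation}

Next let $q=\dist(\cdot,\Sigma)^2$, which is smooth on $\overline T$. At the point $x+\nu$, with $\nu$ normal to $\Sigma$ at $x$, let $\pm\lambda$ be the eigenvalues of the shape operator of $\Sigma$ in the direction $\nu$. The Hessian of $q/2$ has the eigenvalues $-\lambda/(1-\lambda)$ and $\lambda/(1+\lambda)$, and the others equal $1$. The sum of the two smallest is $-2\lambda^2/(1-\lambda^2)$. So there is $C_0$, independent of $r$, such that
\begin{equation}\label{ecu: q}
\Delta q\geq-C_0\,q\quad\text{on every minimal surface in }T.
\end{equation}
We fix $r$ so that these statements hold, $2C_0r^2<1$, and the tubes around different curves of $c$ are disjoint.

Choose a collar $\partial S\times[0,3d]$ in $S$ which is disjoint from $\supp V$ and is mapped by $X$ into the annuli $\Sigma$ and the tubes of radius $r/2$. Put
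\[
C=\partial S\times[0,2d],\qquad \Omega=\overline{S\setminus C},\qquad B=\partial S\times[d,3d].
\]
Thus $B$ is a band around the interface $\partial\Omega$. We decrease $\ve_0$ so that graphs over the collar with $\|w\|_*\leq\ve_0$ lie in the tubes.

An \emph{admissible pair} consists of two disjoint Jordan curves in $T$, each homotopic to $\G$. A \emph{minimal annulus} spanning the pair is a continuous map $u:(\R/2\pi\Z)\times[0,L]\to T$, conformal and harmonic inside, which maps the boundary circles monotonically onto the two curves. To compare maps with different $L$, we rescale the second variable.

\begin{lemma}\label{lem: annuli}
The following assertions hold.
\begin{enumerate}[\rm (a)]
\item A rectifiable admissible pair is spanned by a minimal annulus which has least area among all annuli in $T$ spanning it.
\item If admissible pairs converge uniformly to an admissible pair, then any minimal annuli spanning them subconverge uniformly to a minimal annulus spanning the limit. The convergence is $C^2$ up to a boundary circle if the corresponding curves are bounded in $C^{2,\alpha}$ and converge to a regular curve.
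\item A minimal annulus spanning the boundary of a component of $X(C)$ is a conformal diffeomorphism onto that component.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply (F3) in $\widehat T$. By \eqref{ecu: rho} and the maximum principle, the annulus lies in $T$.

(b) Let $u_j$ be the annuli and $L_j$ their heights. If $L_j\to\infty$, the gradients of the bounded harmonic maps $u_j$ tend to zero on the middle circle. This is impossible, because its image is homotopic to $\G$.

Suppose $L_j\to0$. The two boundary parametrizations are monotone, so there is an interval of length $\sqrt{L_j}$ on which both have oscillation tending to zero. Dilate by $1/L_j$ about its midpoint. In the limit we get a bounded conformal harmonic map of a strip, with two different constant boundary values. Such a map is affine of rank one, a contradiction.

So we may assume $L_j\to L\in(0,\infty)$. By Helly's theorem we may also assume that the boundary parametrizations converge pointwise. Then $u_j$ converges smoothly in the interior to a conformal harmonic map with the limit boundary values, and this map is not constant on the middle circle. By Lemma \ref{lem: douglas}, the limit parametrizations are homeomorphisms. Monotone maps with a continuous pointwise limit converge uniformly, so $u_j$ converges uniformly by the maximum principle. The image of the limit lies in $T$, by \eqref{ecu: rho}.

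If the curves on one side are bounded in $C^{2,\alpha}$, the corresponding half of $u_j$ has bounded boundary length. By \eqref{ecu: rho} it has bounded area, and (F4) applies.

(c) On the annulus put $\psi=2r^2-\rho$, so that $r^2\leq\psi\leq2r^2$. Suppose that $\mu=\max(q/\psi)>0$. By \eqref{ecu: rho} and \eqref{ecu: q},
\[
\Delta(q-\mu\psi)\geq-2C_0r^2\mu+\mu>0 .
\]
So $q-\mu\psi$ is subharmonic. It is negative on the boundary and vanishes somewhere, which is absurd. Hence $q=0$, and we have a holomorphic or antiholomorphic map into $\Sigma$. The argument principle finishes the proof.
\end{proof}

For a normal field $\g$ along $\partial\Omega$, we also write $\g$ for the curves $X+\g$. Let
\[
\K=\{\g:\ \|\g\|_{C^{2,\alpha}(\partial\Omega)}\leq\ve\}.
\]
This set is convex, and compact in the $C^2$ topology. We fix $\ve>0$ so small that, for every $\g\in\K$:
\begin{enumerate}[\rm ({K}1)]
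\item There is a minimal field $w_\g$ on $\Omega$ with boundary values $\g$ and $\|w_\g\|_*\leq\ve_0/2$. It depends continuously on $\g$ for the $C^2$ topologies.
\item Any minimal annuli spanning $\g$ and $c$, one in each tube, are $C^2$ diffeomorphisms onto the graph of a field over $C$ with $\|\cdot\|_*\leq\ve_0/2$.
\end{enumerate}
Property (K1) comes from the implicit function theorem, the $C^{2,\alpha}$ bound and uniqueness. If (K2) failed for a sequence $\g\to0$ in $C^{2,\alpha}$, we would contradict parts (b) and (c) of Lemma \ref{lem: annuli}.

\subsection{Proof of Lemma \ref{lem: main}}

\subsubsection*{Step 1: minimizing over the interface}
Assume first that the $c_j$ are smooth. For large $j$ and $\g\in\K$, the curves of $\g$ and $c_j$ form an admissible pair in each tube. Let $a_j(\g)$ be the sum of the least areas given by Lemma \ref{lem: annuli}(a). Two curves $\g,\g'\in\K$ are joined by a ruled band of area at most $\mathrm{const}\,\|\g-\g'\|_\infty$, so $a_j$ is continuous. Choose $\g_j\in\K$ minimizing
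\[
\Psi_j(\g)=A_\Omega(w_\g)+a_j(\g),
\]
and let $u_j$ be least area annuli spanning $\g_j$ and $c_j$.

Pass to a subsequence such that $\g_j\to\g\in\K$ in $C^2$ and $u_j$ converges as in Lemma \ref{lem: annuli}(b). By (K2), the limit is a graph over $C$. Together with $w_\g$, it defines a Lipschitz field $w$ on $S$. This field vanishes on $\partial S$, is minimal on $\Omega$ and on $C$, and satisfies $\|w\|_*\leq\ve_0/2$.

The convergence of $u_j$ is $C^2$ away from the outer boundary. So, for large $j$, a subannulus adjacent to each inner boundary is mapped diffeomorphically onto a graph over $B\cap C$. Together with $w_{\g_j}$, these graphs define a Lipschitz field $w_j$ on $\Omega\cup B$. It converges to $w$ in $C^2$ on $\Omega$ and on $B\cap C$, and smoothly near $\partial B$.

\subsubsection*{Step 2: a comparison principle}
Let $\widetilde w$ be a Lipschitz field on $B$ with $\|\widetilde w\|_*\leq\frac34\ve_0$, equal to $w_j$ on $\partial B$, and such that $\widetilde\g=\widetilde w|_{\partial\Omega}$ belongs to $\K$. We claim that, for large $j$,
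\begin{equation}\label{ecu: comparison}
A_B(\widetilde w)\geq A_B(w_j).
\end{equation}
Extend $\widetilde w$ to $\Omega$ by $w_j$. The extension has norm $\|\cdot\|_*$ at most $\ve_0$, provided that $\|\widetilde w\|_\infty\leq\frac14\ve_0$ or that $\widetilde w$ is sufficiently close to $w_j$ in $\|\cdot\|_*$. We only claim \eqref{ecu: comparison} in these two cases, which are the ones used below. The extension is minimal near $\supp V$. By \eqref{ecu: convex},
\[
A_\Omega(\widetilde w)\geq A_\Omega(w_{\widetilde\g}).
\]
On the other side, replace the graph of $w_j$ over $B\cap C$ by that of $\widetilde w$ in the annuli $u_j$. The new annuli span $\widetilde\g$ and $c_j$, so their area is at least $a_j(\widetilde\g)$. Adding the two inequalities,
\[
\Psi_j(\g_j)-A_B(w_j)+A_B(\widetilde w)\geq\Psi_j(\widetilde\g)\geq\Psi_j(\g_j),
\]
which proves \eqref{ecu: comparison}.

\subsubsection*{Step 3: the pieces fit together}
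Let $\chi$ be a smooth function supported in the interior of $B$ and equal to $1$ on $\partial\Omega$. For small $s>0$, the field $(1-s\chi)w_j$ has trace $(1-s)\g_j\in\K$. By \eqref{ecu: comparison}, $A_B'(w_j)[\chi w_j]\leq0$. In the limit, $A'_S(w)[\chi w]\leq0$. The field $(1-\chi)w$ vanishes on $\partial\Omega\cup\partial S$, and $w$ is minimal on $\Omega$ and on $C$. Hence
\[
A_S'(w)[w]=A'_S(w)[\chi w]\leq0 .
\]
Now \eqref{ecu: convex}, with $D=S$, $w_0=0$ and $w_1=w$, gives $w=0$.

In particular $w_j|_{\partial B}\to0$ in $C^{2,\alpha}$. Let $\widetilde w_j$ be the small minimal field on $B$ with these boundary values. It tends to zero in $C^{2,\alpha}$, so its trace on $\partial\Omega$ belongs to $\K$ for large $j$. By \eqref{ecu: comparison} and \eqref{ecu: convex},
\[
A_B(\widetilde w_j)\geq A_B(w_j)\geq A_B(\widetilde w_j)+\tfrac\kappa2\|w_j-\widetilde w_j\|^2 .
\]
Therefore $w_j=\widetilde w_j$ on $B$. That is, the graph of $w_{\g_j}$ and the annuli $u_j$ join smoothly along $\g_j$.

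\subsubsection*{Step 4: arbitrary contours}
The preceding steps apply to a subsequence of any sequence of smooth contours tending to $c$. So every smooth contour $c'$ close enough to $c$ has an interface $\g'\in\K$ and least area annuli $u'$ such that:
\begin{enumerate}[\rm (i)]
\item The graph of $w_{\g'}$ and the annuli $u'$ join to form a minimal graph over $B$.
\item As $c'\to c$, we have $w_{\g'}\to0$ in $C^2$. Moreover, up to rotations of the cylinders, $u'$ tends to a conformal parametrization of $X|_C$, uniformly, and in $C^2$ away from the outer boundary.
\end{enumerate}
If $c'$ is any contour close enough to $c$, approximate it by smooth contours, and pass to the limit using (K1) and Lemma \ref{lem: annuli}(b). This gives $\g'$ and $u'$ satisfying (i) and (ii), where $u'$ is now a limit of least area annuli.

Apply this to $c'=c_j$, and write again $\g_j,u_j$. Identify the cylinders with $C$ through the conformal parametrization in (ii). In the interior of $B\cap C$, the parametrization $u_j$ and the parametrization as a graph differ by a diffeomorphism which tends smoothly to the identity. Interpolating between them, we obtain a branched solution on $S$ which tends to $X$ in $\F$. Its boundary values are $c_j\circ k_j$, where the $k_j$ are homeomorphisms tending to the identity. Compose with an extension of $k_j^{-1}$ supported in a collar of width $1/j$. The resulting maps $X_j$ satisfy (L\ref{lem: main}.1) and (L\ref{lem: main}.2).

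\subsubsection*{Step 5: branch points in $\R^3$}
Let $n=3$, let $j$ be large, and assume that $c_j$ is rough. Let $u:A\to T$ be one of the annuli $u_j$. If $u$ had a true branch point, (F5) would decrease its area by a modification on a small disk. After adding a thin ruled band, the same modification would decrease the area of the least area annuli which converge to $u$. So every branch point is false.

We exclude false branch points by a simple case of the argument in \cite{GOR}. At each interior point of $A$, the map $u$ determines a germ of an embedded minimal surface. By analyticity, these germs form a connected Hausdorff surface $\widehat A$. We have $u=v\circ p$, where $v:\widehat A\to\R^3$ is an immersion and $p:A^\circ\to\widehat A$ is onto and locally of the form $z\mapsto z^k$.

Let $E\subset\widehat A$ be the closed set of points mapped by $v$ into $c_j(\partial S)$. It is totally disconnected, since otherwise a subarc of $c_j$ would lie in an analytic surface. So $\widehat A\setminus E$ is connected and dense. By (ii), no interior point of $A$ is mapped to the curve $\g_j$, and the points of $u(A)$ near that curve have only one preimage. The first fact shows that $p$ is proper over $\widehat A\setminus E$, and the second that it has degree one there. Hence $p$ has no branch points, and $X_j$ is a solution.

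Finally, $u$ is stable, being a limit of least area annuli. If $X_j$ were complete, $u$ would contain points arbitrarily far from its inner boundary. By (F6) it would contain arbitrarily large, almost flat disks. This is impossible, because $u$ is bounded. Thus (L\ref{lem: main}.3) holds. \qed

\section{Complete minimal surfaces spanning generic contours}

The first two theorems of the introduction are contained in the following one and in Corollary \ref{cor: jordan}.

\begin{theorem}\label{teo: main}
Let $n\geq3$ and $m\geq1$. A generic contour $c$ in $\R^n$ with $m$ components has the following properties, for every $g\geq0$.
\begin{enumerate}[\rm (I)]
\item The complete solutions form a dense $G_\delta$ subset of $\SS_c(S_{g,m})$. If $n\geq5$, so do the complete injective solutions.
\item If $c$ is a uniform limit of contours having a solution of genus $g$, then $c$ has a complete solution of every genus $g'\geq g$.
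\item If $n=3$, every nonempty open subset of $\SS_c(S_{g,m})$ contains incomplete solutions, and uncountably many inequivalent complete solutions.
\item Each curve of $c$ has Hausdorff dimension $1$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{teo: main}}

There are countably many genera, so they can be treated one at a time. We first check that $\pi:\SS\to\J$ satisfies the hypothesis of Lemma \ref{lem: baire}.

Let $U=\widetilde U\cap\SS$ be nonempty, with $\widetilde U$ open in $\F$. By Lemma \ref{lem: approx}(b), $U$ contains a nonflat regular solution $X$. By Lemma \ref{lem: main}, there is a neighborhood $W$ of $\pi(X)$ such that every $c'\in W$ has a nonflat branched solution in $\widetilde U$. If $n\geq4$, Lemma \ref{lem: approx}(c) gives $W\subset\overline{\pi(U)}$. If $n=3$, then (L\ref{lem: main}.3) allows us to choose $W$ so that
\begin{equation}\label{ecu: rough}
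\text{every rough $c'\in W$ has an incomplete solution in $U$.}
\end{equation}
Rough contours are dense, so again $W\subset\overline{\pi(U)}$.

\noindent$\bullet$ Statement (I) follows from Lemma \ref{lem: baire} and Lemma \ref{lem: approx}(a).

\noindent$\bullet$ Put $P_g=\pi(\SS(S_{g,m}))$. By Lemma \ref{lem: baire}, each $\overline{P_g}\setminus P_g$ is meager. By Lemma \ref{lem: approx}(d), $\overline{P_g}\subset\overline{P_{g'}}$ for $g'\geq g$. So a generic contour which lies in $\overline{P_g}$ lies in every such $P_{g'}$. Together with (I), this proves (II).

\noindent$\bullet$ Let $n=3$. For open $U\subset\SS$, let $W(U)$ be the union of all open sets $W$ satisfying \eqref{ecu: rough}. Regular solutions are dense in $U$, so $\pi(U)\subset\overline{W(U)}$. A generic contour $c$ is rough, and avoids the nowhere dense sets $\partial W(U)$ for all $U$ in a countable basis. For such a contour, the incomplete solutions are dense in $\SS_c$.

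Suppose that the complete solutions in a nonempty open subset of $\SS_c$ fall into countably many equivalence classes. By (I) and Baire's theorem, the closure of one class has nonempty interior. So there are a complete solution $X$ and diffeomorphisms $\phi_k$ of $S^\circ$ such that $X\circ\phi_k$ converges to an incomplete solution $Y\in\SS_c$.

Choose $p\in S^\circ$ with $Y(p)\notin c(\partial S)$. The points $\phi_k(p)$ stay in a compact subset of $S^\circ$. Since $X$ is complete and the metrics induced by $X\circ\phi_k$ converge, a subsequence of $\phi_k$ converges to a local isometry $\phi$ with $Y=X\circ\phi$. The cluster set in $S$ of an end of $S^\circ$ under $\phi$ is a continuum, which $X$ maps onto a curve of $c$. If this continuum met $S^\circ$, it would contain a nondegenerate continuum inside a small disk of $S^\circ$. A subarc of $c$ would then lie in a smooth surface, contrary to roughness. So $\phi$ is proper, and $Y$ is complete. This contradiction proves (III).

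\noindent$\bullet$ For $s>1$ and $\eta>0$, consider the contours whose image has a finite cover by open balls with $\sum(\mathrm{diam})^s<\eta$. They form an open set, which contains all smooth contours. Taking $s=1+1/k$ and $\eta=1/k$, we see that a generic contour has Hausdorff dimension at most $1$. A Jordan curve has dimension at least $1$. This proves (IV), and the theorem. \qed

\subsection{Some consequences of Theorem \ref{teo: main}}

For a single curve, the hypothesis in (II) always holds with $g=0$, by Lemma \ref{lem: approx}(d).

\begin{corollary}\label{cor: jordan}
A generic Jordan curve in $\R^n$, $n\geq3$, has complete solutions of every genus. There are uncountably many inequivalent ones of each genus if $n=3$, and there are injective ones if $n\geq5$.
\end{corollary}

Several curves which are far apart bound no connected minimal surface, so some hypothesis is needed when $m\geq2$. We showed above that each nonempty open subset of $\SS$ has a somewhere dense image. Hence $\overline{P_g}$ is the closure of its interior, and (II) gives the following strengthening of the density theorem in \cite{A}.

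\begin{corollary}
Every contour which has a solution of genus $g$ lies in the closure of an open set of contours whose generic element has complete solutions of every genus $g'\geq g$.
\end{corollary}

The next statement concerns the classical Plateau problem. It follows from Lemma \ref{lem: main} and parts (b) and (d) of Lemma \ref{lem: approx}.

\begin{corollary}
For each $g\geq0$, the Jordan curves in $\R^n$ which bound a possibly branched minimal surface of genus $g$ contain a set which is open and dense in the uniform topology.
\end{corollary}

We end by showing that the exceptional set in Theorem \ref{teo: main} contains many nowhere rectifiable curves. Recall that an arc $c$ has \emph{finite $p$-variation} if the sums $\sum|c(t_{i+1})-c(t_i)|^p$ are bounded over all partitions. This holds, for some $p$, whenever the arc has a H\"older parametrization.

\begin{proposition}\label{pro: holder}
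If some subarc of a contour has finite $p$-variation for some $p<\infty$, then the contour has no complete solution.
\end{proposition}

\begin{proof}
We may assume $p>1$. By Lemma \ref{lem: conformal}, a solution is given near the relevant boundary curve by a conformal harmonic map $u$ on $\{R<|z|\leq1\}$. Its boundary values have finite $p$-variation on an open arc $I$. Let $f$ be equal to $u$ on $I$ and to zero on the rest of the unit circle, and let $P$ be the Poisson integral of $f$. Then $u-P$ extends smoothly across $I$.

Summing over arithmetic progressions of step $t$ gives
\[
\int_0^{2\pi}|f(\theta+t)-f(\theta)|^p\,d\theta\leq\mathrm{const}\,|t|.
\]
By H\"older's inequality and the usual bound for the gradient of the Poisson kernel,
\[
\int_0^{2\pi}|\nabla P(\varrho e^{i\theta})|\,d\theta\leq\mathrm{const}\int_{-\pi}^{\pi}\frac{|t|^{1/p}\,dt}{(1-\varrho)^2+t^2}\leq\mathrm{const}\,(1-\varrho)^{1/p-1}.
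\]
The right side is integrable in $\varrho$ up to $1$. So almost every radius ending in $I$ is mapped by $u$ to a curve of finite length.
\end{proof}

\end{document}
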